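\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{prop*}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
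\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tA}{\widetilde{\mathcal{A}}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tV}{\widetilde{\mathcal{V}}}
\newcommand{\tY}{\widetilde{\mathcal{Y}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ee}{\varepsilon}
\newcommand{\twoone}{II$_1$ }

\begin{document}

\title[Tracial small cancellation and sequential commutation]{Tracial small cancellation and sequential commutation in property (T) factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct \twoone factors with property (T) and a unique sequential commutation orbit, which answers a question of Kunnawalkam Elayavalli. Their commutation diameter is at most $60$, and every separable tracial von Neumann algebra embeds into one of them. The proof rests on a small cancellation method for tracial $*$-algebras. It imposes relations on arbitrary unitaries of the algebra, not only on group elements, and keeps the trace positive.
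\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a \twoone factor. Join two Haar unitaries of the ultrapower $M^\cU$ by an edge when they commute. Haar unitaries $u,v\in M$ \emph{sequentially commute} if they lie in one component of this graph, and the supremum of the distances between such $u,v\in M$ is the \emph{commutation diameter} when there is only one orbit \cite{KEP}. Factors with property Gamma have a unique orbit. The first full factor with a unique orbit was built in \cite{CIKE}, and gave the first pair of full factors that are not elementarily equivalent. Further examples appear in \cite{KEP,GJKP}. It was shown in \cite{GKPT} that a factor generated by countably many sequentially commuting unitaries is singly generated. Single generation has since been proved for all separable \twoone factors \cite{OAI}, but it remains largely unknown which factors have a unique orbit.

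The full examples above are increasing unions of amalgamated free products. Each step adds new unitaries to connect a pair of old ones, and the new unitaries must then be connected in turn. Property (T) obstructs this scheme, since a property (T) factor is never generated by a strictly increasing sequence of irreducible subfactors. One can embed a given example into a property (T) factor by \cite{CDI}, but this gives no control on the unitaries of the larger factor. Problem 24 of \cite{KE} asks whether a property (T) factor can have a unique orbit. We show that it can.

\begin{main}\label{main}
Every separable tracial von Neumann algebra $(N,\tau)$ has a trace preserving embedding into a separable \twoone factor $M$ which has property (T) and a unique sequential commutation orbit. In fact, any two Haar unitaries of $M^\cU$ are at distance at most $60$.
\end{main}

The proof gives the following additional information.
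\begin{enumerate}
\item There are Haar unitaries $a,b\in M$, at distance at most $3$, such that every unitary of $M^\cU$ is a product of $21$ unitaries, each commuting with $a$ or with $b$.
\item Given any non-elementary hyperbolic group, one can choose $M$ so that this group has a homomorphism to the unitary group $U(M)$ with $\|\cdot\|_2$-dense image.
\item There are uncountably many pairwise non-isomorphic factors as in the theorem, because no separable \twoone factor is universal \cite{Oz}.
\end{enumerate}

Our approach is to keep a Kazhdan generating set fixed and to pass to quotients instead of extensions. For groups this is the method of Olshanskii \cite{Ol}. Here it is not enough to impose relations on group elements. We must handle a dense set of unitaries, so the relations have the form
\[
\textstyle\sum_g c_g\,g=\text{a long word},
\]
and the quotient is no longer a group algebra. Small cancellation for rings has been studied in \cite{AKPR}. The additional difficulty for us is to find a \emph{positive} trace on the quotient, and to retain enough structure to repeat the step. The structure we retain is an orthogonal normal form relative to a subgroup $G$ of the unitary group, which we call a \emph{$G$-frame} (Definition \ref{frame}). Our main tool is the following statement, proved in a slightly more precise form as Proposition \ref{relation}.

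\begin{prop*}
Let $G=\langle a,c,d,b\mid [a,c],[c,d],[d,b]\rangle$ and let $\cA$ be a tracial $*$-algebra with a $G$-frame. Let $x_0,x_1,x_2\in\cA$ be unitaries such that the elements $g$ and $gx_i^{\pm1}g'$, for $g,g'\in G$, form an orthonormal family. Then $\cA$ has a quotient, again tracial and with a $G$-frame, in which
\[
s_0x_1s_1x_2s_2x_0=1
\]
for some elements $s_k\in G$ of the form $b^ma^mb^m$. The new trace can be made to agree with the old one on any given finite set.
\end{prop*}

The proof has two parts. We first solve the equation freely, with new unitaries $t_k$ in place of $s_k$, and construct a frame relative to $G*\langle t_0,t_1,t_2\rangle$. We then set $t_k=s_k$ by means of a filling theorem, which holds for every frame and is modelled on group theoretic Dehn filling \cite{Os,GM,DGO}. Frames are a linear version of the standard paths of Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS}, whose theorem provides the frame we start from. Our criterion for recognizing a frame uses an argument of Loday and Ronco \cite{LR}. We have not optimized the constant $60$, and we do not know whether $M$ can be Connes embeddable.

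\section{Preliminaries}

Throughout, $\cU$ is a free ultrafilter on $\mathbb N$. A \emph{tracial $*$-algebra} is a unital complex $*$-algebra of countable dimension, spanned by its unitaries and equipped with a faithful tracial state $\tau$. We put $\ip xy=\tau(y^*x)$. Sums, tensor products and free products of such algebras and their subspaces are algebraic, and $\oplus$ denotes an orthogonal sum. A product of subspaces means the span of the products. By Gram--Schmidt, every subspace has an orthonormal linear basis. For a subset $F$ of a group, $\C[F]$ is its span and $F^n$ is the set of products of $n$ of its elements. We call $F$ \emph{symmetric} if $1\in F=F^{-1}$.

We need two facts about the torsion-free group
\begin{equation}\label{G}
G=\langle a,c,d,b\mid [a,c]=[c,d]=[d,b]=1\rangle .
\end{equation}

\begin{lem}\label{retract}
Let $\theta_n:G*\langle t_0,t_1,t_2\rangle\to G$ be the retraction with $\theta_n(t_k)=b^ma^mb^m$, where $m=(k+1)n$. Then $\theta_n$ is injective on any given finite set for all large $n$.
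\end{lem}

\begin{proof}
It suffices to show that a nontrivial element $w$ of the kernel of the retraction onto $\langle c,d\rangle=\Z^2$ eventually survives. In $G$ this kernel is free on $a_j=d^jad^{-j}$ and $b_i=c^ibc^{-i}$. In the free product it has the additional free generators $t_{k,i,j}=c^id^jt_kd^{-j}c^{-i}$, and $\theta_n(t_{k,i,j})=b_i^ma_j^mb_i^m$.

Write $w$ as a reduced word. Two consecutive $t$-letters, separated by a word $f$ in the other generators, contribute
\[
a_j^{\pm m}\,(b_i^{\pm m}fb_{i'}^{\pm m'})\,a_{j'}^{\pm m'} .
\]
For large $n$ the bracket reduces to a word that begins and ends with $b$-letters, unless $f=1$, $i=i'$ and the exponents are opposite. In that case $j\ne j'$, since $w$ is reduced. The words before the first and after the last $t$-letter cannot cancel the adjacent power of $b_i$. So none of the syllables $a_j^{\pm m}$ cancels.
\end{proof}

\begin{lem}\label{group}
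Every non-elementary hyperbolic group has a quotient $\Gamma$ which has property (T), is generated by torsion elements and properly contains $G$, and for which there are $R=R^{-1}\subset\Gamma$ and a finite symmetric $B\subset G$ such that:
\begin{enumerate}
\item multiplication $G\times R\times G\to\Gamma\setminus G$ is a bijection;
\item $RgR\subset R$ for $g\in G\setminus B$;
\item each element of $R$ has only finitely many factorizations $r_0g_1r_1\cdots g_nr_n$ with $n\geq 0$, $r_i\in R$ and $g_i\in G\setminus B$.
\end{enumerate}
\end{lem}

\begin{proof}
Any two non-elementary hyperbolic groups have a common non-elementary hyperbolic quotient (\cite{Ol}; see also \cite[Theorem 1.4]{AMO}). Apply this to the given group, a cocompact lattice in $Sp(2,1)$, and $\Z/2*\Z/3$. By \cite[Theorem 1.1]{AMO}, a non-elementary hyperbolic group has a quotient which is properly hyperbolic relative to any prescribed finitely generated group. This gives $\Gamma$, hyperbolic relative to $G$.

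The closest point projections $p_Z(X)\subset Z$ between distinct left cosets of $G$, taken in a Cayley graph of $\Gamma$, satisfy the projection axioms of \cite{BBF}; see \cite{Si}. By \cite[Theorem 4.1]{BBFS} there are a constant $\kappa$ and $\Gamma$-invariant symmetric functions $d_Z(X,X')$, at uniformly bounded distance from $\operatorname{diam}(p_Z(X)\cup p_Z(X'))$, such that:
\begin{itemize}
\item $d_Z(X,X)\le\kappa$;
\item for given $X,X'$, only finitely many $Z$ satisfy $d_Z(X,X')>\kappa$;
\item if $d_{X'}(X,Z)>\kappa$, then $d_Z(X,\cdot)=d_Z(X',\cdot)$.
\end{itemize}
The group $\Gamma$ acts freely on the set of pairs $(Z,d_Z(X,\cdot))$. Indeed, if $\gamma$ fixes such a pair, then the sets $\gamma^np_Z(X)$ stay in a bounded region, so $\gamma$ is a torsion element of a conjugate of $G$. We can therefore choose, equivariantly, a point $\pi_Z(X)\in Z$ which depends only on this pair and is uniformly close to $p_Z(X)$. Put
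\[
R=\{r\in\Gamma\setminus G:\ \pi_G(rG)=1,\ \pi_{rG}(G)=r\}.
\]
Equivariance gives $R=R^{-1}$ and (1). For $r,r'\in R$ and $g\in G$, the cosets $X=G$, $X'=rG$, $Z=rgr'G$ satisfy $\pi_{X'}(X)=r$ and $\pi_{X'}(Z)=rg$. If $g$ lies outside a large enough finite set $B$, then $d_{X'}(X,Z)>\kappa$. Hence $X\neq Z$, $\pi_X(Z)=\pi_X(X')=1$ and $\pi_Z(X)=\pi_Z(X')=rgr'$, which is (2). Finally, a factorization of $r$ as in (3) is determined by its intermediate cosets $Z$. By (2) these are distinct and satisfy $d_Z(G,rG)>\kappa$.
\end{proof}

\section{Proofs of main results}

Until Proposition \ref{relation}, $G$ denotes an arbitrary infinite countable group, except in Lemma \ref{base}.

\subsection{Frames}

\begin{defn}\label{frame}
Let $\cA$ be a tracial $*$-algebra and $G<U(\cA)$. A \emph{$G$-frame} consists of a subspace $Y=Y^*\subset\cA$ and a finite symmetric set $B\subset G$ such that multiplication is an isometry of
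\begin{equation}\label{fock}
\C[G]\oplus\bigoplus_{n\ge1}\C[G]\otimes Y\otimes\big(\C[G\setminus B]\otimes Y\big)^{\otimes(n-1)}\otimes\C[G]
\end{equation}
onto $\cA$. In \eqref{fock} the elements of $G$ are orthonormal.
\end{defn}

The corresponding products $g_0y_1g_1\cdots y_ng_n$, $n\ge0$, are the \emph{normal words}. The $g_i$ are their \emph{angles}, and $g_1,\dots,g_{n-1}$ are the \emph{inner} angles. Let $\cY$ be the span of the normal words with $n\ge1$ and $g_0=g_n=1$. Then:
\begin{itemize}
\item[(A)] $\cY=\cY^*$, and multiplication is an isometry of $\C[G]\oplus(\C[G]\otimes\cY\otimes\C[G])$ onto $\cA$;
\item[(B)] $\cY g\cY\subset\cY$ for all $g\in G\setminus B$.
\end{itemize}
These two properties alone imply that, for $y_i\in\cY$ and $g_i\in G$,
\begin{equation}\label{tri}
\tau(y_1g_1y_2g_2y_3g_3)\ne0\ \text{ and }\ g_1\notin B\quad\Longrightarrow\quad g_2=g_3=1 .
\end{equation}
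The next lemma recovers a frame from them.

\begin{lem}\label{criterion}
Let a subspace $\cY\subset\cA$ and a finite symmetric set $B\subset G$ satisfy (A) and (B). Put $K=\C[G\setminus B^2]$ and $\cY_n=\cY(K\cY)^n$. Say that $z\in\cY$ has \emph{finite depth} if $z\perp\cY_n$ for some $n$. Assume that:
\begin{itemize}
\item[(C)] for each $z\in\cY$, the bilinear form $(\xi,g\otimes\eta)\mapsto\ip{\xi g\eta}{z}$ on $\cY\times(K\otimes\cY)$ has finite rank;
\item[(D)] $\cA$ is generated by $G$ and the elements of finite depth.
\end{itemize}
Then $(\cY\cap\cY_1^\perp,B^2)$ is a $G$-frame.
\end{lem}

\begin{proof}
We first show that every element of $\cY$ has finite depth. Let $z,z'\in\cY$ be orthogonal to $\cY_n$, and let $\xi,\eta\in\cY_n$ and $h,h',k\in G$. For $y\in\cY$ and $f\notin B$ we have $\xi f^{-1}y^*\in\cY_n$. Hence $z'h\xi$ is orthogonal to $Gyf$. It is also orthogonal to $G$, so $z'h\xi\in\C[G]\cY\C[B]$. Likewise $\eta h'z\in\C[B]\cY\C[G]$. By (A),
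\[
\tau(zkz'\cdot h\xi g\eta h')=\tau\big((z'h\xi)g(\eta h'z)k\big)=0\qquad(g\notin B^2).
\]
So all the $\cY$-components of $zkz'$ are orthogonal to $\cY_{2n+1}$. Now use (D).

When one variable of the form in (C) is fixed, the resulting functional is given by an inner product, by (A). As the form has finite rank, multiplication $\cY\otimes K\otimes\cY\to\cY$ has an adjoint $\partial$ with values in the algebraic tensor product. We claim that
\begin{equation}\label{leibniz}
\partial(\xi g\eta)=\xi\otimes g\otimes\eta+\xi g\cdot\partial\eta+\partial\xi\cdot g\eta\qquad(\xi,\eta\in\cY,\ g\notin B^2).
\end{equation}
Take $\xi',\eta'\in\cY$ and $g'\notin B^2$, and use (A) to expand
\[
\xi'^*\xi=\ip{\xi}{\xi'}1+\sum_{f,f'\in G}fp_{f,f'}f',\qquad
\eta\eta'^*=\ip{\eta}{\eta'}1+\sum_{h,h'\in G}hq_{h,h'}h'
\]
with coefficients in $\cY$. Then
\[
\ip{\xi g\eta}{\xi'g'\eta'}=\delta_{g,g'}\ip\xi{\xi'}\ip\eta{\eta'}+\sum_{f'gh=1,\ fh'=g'}\tau(p_{f,f'}q_{h,h'}).
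\]
By \eqref{tri}, if one index of a nonzero coefficient is outside $B$, the other index is $1$. Since $g,g'\notin B^2$, only $(f,f',h,h')=(1,g^{-1},1,g')$ and $(g',1,g^{-1},1)$ can contribute. With $y$ running over an orthonormal basis of $\cY$, these two terms are
\[
\sum_y\ip{\xi gy}{\xi'}\ip{\eta}{yg'\eta'}\qquad\text{and}\qquad\sum_y\ip{\xi}{\xi'g'y}\ip{yg\eta}{\eta'} .
\]
This proves \eqref{leibniz}.

We finish as in \cite{LR}. Put $Y=\ker\partial=\cY\cap\cY_1^\perp$. Let $\mu_n$ be multiplication on $\cY\otimes(K\otimes\cY)^{\otimes n}$. Its adjoint $\mu_n^*$ is an iterate of $\partial$. By \eqref{leibniz}, on $Y\otimes(K\otimes Y)^{\otimes n}$ we have $\mu_n^*\mu_n=\mathrm{id}$, and $\mu_m^*\mu_n=0$ for $m>n$. This gives the isometry. If $z\in\cY$ and $\mu_{n+1}^*z=0$, then $\mu_n^*z$ is killed by $\partial$ in each $\cY$-leg, so it lies in $Y\otimes(K\otimes Y)^{\otimes n}$. Then $\mu_n^*$ kills $z-\mu_n\mu_n^*z$. Surjectivity follows by induction on $n$.
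\end{proof}

\begin{lem}\label{base}
For $G<\Gamma$ as in Lemma \ref{group}, the group algebra $\C[\Gamma]$ with its canonical trace has a $G$-frame $(Y,B)$ with $Y\cap\Gamma\ne\varnothing$.
\end{lem}

\begin{proof}
Apply Lemma \ref{criterion} to $\cY=\C[R]$. The resulting space $Y$ is nonzero and is spanned by group elements.
\end{proof}

\begin{lem}\label{free}
Let $(Y,B)$ be a $G$-frame of $\cA$, let $\cP$ be a tracial $*$-algebra, and put $\cP^\circ=\cP\ominus\C1$. Then $\cA*\cP$, with the free product trace, has a $G$-frame $(Y',B)$ with $Y\oplus\cP^\circ\subset Y'$.
\end{lem}

\begin{proof}
Write each $\cA$-letter of a reduced word in normal form, and cut the result at all angles outside $B$. With $L=\C[B\setminus\{1\}]\oplus\C[B]Y\C[B]$, this shows that we may take
\[
Y'=Y\oplus\bigoplus_{n\ge0}(\C1\oplus Y\C[B])\,\cP^\circ(L\cP^\circ)^n\,(\C1\oplus\C[B]Y).\qedhere
\]
\end{proof}

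Given a frame, put
\[
\cV=\C1\oplus\cY\C[G],\qquad\cW=\cV^*,\qquad\text{so that}\qquad\cA=\bigoplus_{g\in G}g\cV=\bigoplus_{g\in G}\cW g .
\]
For a finite symmetric set $F\supset B$, let $\cA(F)$ be the span of the normal words, of any length, with all angles in $F$.

\begin{lem}\label{bounds}
We have $\cA(F)\cW\subset\cW\C[F]$, $\ \cV\cA(F)\subset\C[F]\cV$ and $\cA(F)\cA(F)\subset\cA(F^4)$.
\end{lem}

\begin{proof}
For the first inclusion it is enough to consider $yky'$ with $y\in\cY\cap\cA(F)$, $k\in G$ and $y'\in\cY$. Its component in $\C[G]$ is a scalar. If $\xi\in\cY$ and $f'\notin F$, then $y'f'^{-1}\xi^*$ is a sum of normal words with an inner angle outside $F$. So $\ip{yky'}{f\xi f'}=0$ for all $f\in G$. This proves the first inclusion, and the second is its adjoint.

For the third, suppose also that $y'\in\cA(F)$ and $k\in F^2$. The outer angles of $yky'$ lie in $F$ by the first two inclusions. If $g$ occurs as an inner angle, then for some $\xi,\eta\in\cY$ and $f,f'\in G$,
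\[
0\ne\ip{yky'}{f\xi g\eta f'}=\ip{k(y'f'^{-1}\eta^*)g^{-1}}{y^*f\xi}.
\]
Here $k(y'f'^{-1}\eta^*)\in\cW\C[F^3]$ and $y^*f\xi\in\cW\C[F]$. Hence $g\in F^4$.
\end{proof}

\subsection{Filling}

\begin{thm}\label{filling}
Let $(Y,B)$ be a $G$-frame of $\cA$ and let $F\supset B^8$ be finite and symmetric. Let $\theta:G\to Q$ be a surjective homomorphism which is injective on $F^{48}$. Then $\theta$ extends to a $*$-homomorphism $\pi$ of $\cA$ onto a tracial $*$-algebra with $Q$-frame $(\pi(Y),\theta(B))$, and $\pi$ preserves the trace on $\cA(F)$.
\end{thm}

\begin{proof}
Let $\cM$ be the inner product space \eqref{fock} formed with $Q,Y,\theta(B)$. We call its elementary tensors \emph{$Q$-words}. Applying $\theta$ to the angles gives an isometry $w\mapsto\bar w$ from $\cA(F^{48})$ into $\cM$.

A \emph{cut} of a $Q$-word $\omega$ is a splitting $\omega=\bar w\,q\,\omega'$ at one of its angles $q$, where $w\in\cW\cap\cA(F^{12})$ is a normal word, possibly $1$, and either $q\notin\theta(F^2)$ or $\omega'$ is empty. The earliest cut is at the first angle outside $\theta(F^2)$, or at the last angle if there is none. For $x\in\cA(F)$, Lemma \ref{bounds} gives $xw=\sum_{f\in F}w_ff$ with $w_f\in\cW\cap\cA(F^{48})$. Define
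\begin{equation}\label{action}
\rho(x)\omega=\sum_{f\in F}\bar w_f\,\big(\theta(f)q\big)\,\omega' .
\end{equation}
This lies in $\cM$, because $\theta(f)q\notin\theta(B)$ unless $\omega'$ is empty.

The result does not depend on the cut. Indeed, if $w$ comes from the earliest cut, a later cut has initial part $wgw'$ with $g\notin F^2$ and $w'\in\cY$. Then $xwgw'=\sum_fw_f(fg)w'$ is already in normal form and lies in $\cW$, so \eqref{action} gives the same vector.

Suppose that $x,x',x'x\in\cA(F)$. Cut $\omega$ at its first angle outside $\theta(F^3)$, or at its last angle if there is none. Then $w_f\in\cA(F^{12})$, and each term of \eqref{action} is displayed with a cut at $\theta(f)q$. Using these cuts, we get $\rho(x')\rho(x)\omega=\rho(x'x)\omega$.

Next let $\omega,\omega_1$ be $Q$-words with letters from an orthonormal basis of $Y$, and suppose $\ip{\rho(x)\omega}{\omega_1}\ne0$. Cut $\omega$ as in the last paragraph. Then $\omega_1$ has a cut $\bar w_1(\theta(f)q)\omega'$ with $f\in F$, and
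\[
\ip{\rho(x)\omega}{\omega_1}=\ip{xw}{w_1f}=\ip{wf^{-1}}{x^*w_1}=\ip{\omega}{\rho(x^*)\omega_1}.
\]
By symmetry the outer terms agree also when the right side is nonzero. So $\rho(x^*)$ is the adjoint of $\rho(x)$.

Let $\pi(y)=\rho(y)$ for $y\in Y$. For $g\in G$, let $\pi(g)$ multiply the first angle on the left by $\theta(g)$; this equals $\rho(g)$ for $g\in F$. Define $\pi$ on a normal word as the product of these operators. By the above, $\pi=\rho$ on $\cA(F)$. To see that $\pi$ is multiplicative, let $y\in Y$ and split a normal word as $wgw'$ at its first angle $g\notin B^2$, or at its last angle if there is none. By Lemma \ref{bounds}, $yw=\sum_{f\in B}w_ff$ lies in $\cA(B^8)\subset\cA(F)$, and $\sum_fw_f(fg)w'$ is in normal form. Thus
\[
\pi(y)\pi(wgw')=\pi(yw)\pi(g)\pi(w')=\pi(ywgw').
\]
So $\pi$ is a $*$-representation of $\cA$ on $\cM$.

For a $Q$-word $\omega$, let $\hat\omega$ be the product of the operators given by its letters and angles. The same computation, splitting at the first angle outside $\theta(B^2)$, shows that the span of the $\hat\omega$ is invariant under left multiplication by $\pi(Y)$ and $\pi(G)$. It therefore equals $\pi(\cA)$. By \eqref{action}, $\hat\omega$ sends the vector $1\in\C[Q]$ to $\omega$. So the state $\tau'$ given by this vector is faithful on $\pi(\cA)$ and identifies $\pi(\cA)$ isometrically with $\cM$. Under this identification the adjoint reverses words, inverts angles and takes adjoints of letters. It is thus antiunitary, which means that $\tau'$ is a trace. Finally $\pi(x)1=\bar x$ for $x\in\cA(F)$, so $\tau'(\pi(x))=\tau(x)$.
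\end{proof}

\subsection{Attaching a triangle}

Call unitaries $x_i\in\cA$, $i\in\Z/3$, \emph{$G$-independent} if the elements $g$ and $gx_i^{\pm1}g'$, for $g,g'\in G$ and $i\in\Z/3$, form an orthonormal family. They need not lie in $\cY$.

\begin{thm}\label{triangle}
Let $(Y,B)$ be a $G$-frame of $\cA$ and let $x_0,x_1,x_2$ be $G$-independent. Then $\tA=\cA*\C[\mathbb F_2]$ contains unitaries $t_0,t_1,t_2$ such that
\[
t_0x_1t_1x_2t_2x_0=1,
\]
the group $\tG=\langle G,t_0,t_1,t_2\rangle$ is the free product of $G$ and the free group on the $t_i$, and $\tA$ is generated by $\cA$ and $\tG$. Moreover $\tA$ has a $\tG$-frame $(\widetilde Y,\widetilde B)$ with $Y\subset\widetilde Y$.
\end{thm}

The proof occupies this subsection. Let $e_1,e_2$ be the generators of $\mathbb F_2$, and put $e_0=1$ and $e_{ij}=e_i^{-1}e_j$. A \emph{reduced word with $n$ crossings} is a product
\begin{equation}\label{word}
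w_0e_{i_1j_1}w_1\cdots e_{i_nj_n}w_n,\qquad i_r\ne j_r,\quad w_r\in\cA,\quad\tau(w_r)=0\text{ if }j_r=i_{r+1}.
\end{equation}
Each element of $\mathbb F_2$ is uniquely such a word with all $w_r=1$. So $\tA$ is the orthogonal sum, over all index sequences, of the tensor products of the letter spaces in \eqref{word}. Let $\cT_i$ be the span of the reduced words with $n\geq1$, $w_0=1$ and $i_1=i$, and let $\cR_i=\tA\ominus\cT_i$. Then
\[
\tA=\cA\oplus\bigoplus_i\cA\otimes\cT_i,\qquad\cT_i=\bigoplus_{j\ne i}e_{ij}\cR_j .
\]

View $\Z/3$ as the set of \emph{corners} of a triangle. At the corner $i$ there are two \emph{half-edges} $h=(i,\pm)$. Write $\hat h=(i,\mp)$ for the other half-edge at that corner, and $\bar h=(i\pm1,\mp)$ for the other half of the same side. Put
\[
u_{(i,+)}=1,\qquad u_{(i,-)}=x_i,\qquad t_h=u_he_{i,i\pm1}u_{\bar h}^*,\qquad t_i=t_{(i,+)} .
\]
Then $t_{\bar h}=t_h^{-1}$ and $t_ix_{i+1}=e_{i,i+1}$. This gives the stated relation, and shows that $\cA$ and the $t_i$ generate $\tA$. Until Lemma \ref{wander}, $\tG$ denotes the abstract free product.

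We need to assign to each word a leftmost $\tG$-angle which does not change when a large angle further to the right is varied. A letter $w$ followed by the corner $i$ can be read through the normal form of $w$ or of $wx_i^*$, and in general these readings do not commute. We will let the rest of the word decide which reading to use.

A \emph{label at $i$} is either a half-edge at $i$ or the corner $i$ itself. The label $h$ \emph{allows} the half-edge $h$, and the label $i$ allows both half-edges at $i$.

Choose a unit vector $v=yg_0$, with $y\in Y$ and $g_0\in G$ not occurring as a last angle of any $x_i$. Let $\sigma_i$ be the isometry of $\cA$ which exchanges $gx_i$ and $gv$ for every $g\in G$ and fixes the orthogonal complement of these vectors. It commutes with left multiplication by $G$. Define
\[
\cV_h=\cV u_h,\qquad\cV_i=\sigma_i\cV .
\]
For each label $\gamma$ we have $\cA=\bigoplus_gg\cV_\gamma$, and $u_h\in\cV_\gamma$ if $\gamma$ allows $h$. Let $\cV_\gamma^\circ$ be the orthogonal complement in $\cV_\gamma$ of these vectors $u_h$.

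Fix a finite symmetric $F\supset B$ with $v,x_0,x_1,x_2\in\cA(F)$, and put $S=F^7$. For labels $\gamma,\delta$ at the same corner,
\begin{equation}\label{gauges}
\cV_\gamma\subset\C[F^3]\cV_\delta,\qquad\qquad\cY g\cV_\gamma\subset\cV_\gamma^\circ\quad(g\notin F^3).
\end{equation}
The first inclusion follows from $\cV x_i^{\pm1}\subset\C[F]\cV$ and $\sigma_i\cV\subset\C[F^2]\cV$. The second is clear for $\gamma=h$. For $\gamma=i$, the space $\cY g\cV_i$ is contained in the span of the normal words of $\cV$ with an angle outside $F$. These are fixed by $\sigma_i$ and are orthogonal to $1$ and $x_i$.

For a half-edge $\alpha$ and a label $\gamma$, define the \emph{test space}
\[
T(\alpha,\gamma)=u_\alpha^*\C[G\setminus S]\cV_\gamma\ \oplus\bigoplus_{h\text{ allowed by }\gamma}u_\alpha^*\C[S]u_h .
\]
We call the first summand its \emph{deep part} and the rest its \emph{finite part}. These spaces, like all those whose complements we take below, are ranges of orthogonal projections defined on the algebra itself.

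\begin{lem}\label{tests}
Let $\alpha$ be a half-edge at $j$ and $\beta$ a half-edge at $i$. Let $\gamma$ allow $\beta$, and let $\delta$ allow $\alpha$.
\begin{enumerate}
\item The projection onto $\cV_\alpha^*\C[G\setminus S]u_\beta$ commutes with the projection onto $u_\alpha^*g\cV_\gamma$ for each $g\in G$. Each $u_\alpha^*gu_h$, with $h$ at $i$, is an eigenvector of the former.
\item The projections onto $T(\alpha,\gamma)$ and $T(\beta,\delta)^*$ commute.
\item If $i\ne j$, then $T(\alpha,\gamma)\perp T(\hat\alpha,\gamma)$. If $i=j$, each of these spaces contains $1$ or is orthogonal to $1$, and their intersections with $1^\perp$ are orthogonal.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P^\gamma_g$ be the projection onto $u_\alpha^*g\cV_\gamma$. Let $P^\gamma$ and $Q^\delta$ be the projections onto $u_\alpha^*\C[G\setminus S]\cV_\gamma$ and $\cV_\delta^*\C[G\setminus S]u_\beta$. The projections $P_g^\beta$ and $Q^\alpha$ commute, since they read the two outer angles of the normal form of $u_\alpha wu_\beta^*$.

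By \eqref{gauges}, the range of $Q^\delta$ lies in $u_\alpha^*\cW\C[G\setminus F^3]u_\beta$. This space is spanned by vectors $u_\alpha^*gw$ with $w=u_\beta$, or with $w=yg'u_\beta$, $y\in\cY$, $g'\notin F^3$. Each such $w$ lies in $\cV_\beta\cap\cV_\gamma$. Hence $P_g^\gamma Q^\delta=P^\beta_gQ^\delta$, and by symmetry $Q^\delta P^\beta=Q^\alpha P^\beta$. It follows that
\[
P^\gamma_gQ^\alpha=P_g^\beta Q^\alpha\qquad\text{and}\qquad P^\gamma Q^\delta=P^\beta Q^\delta=P^\beta Q^\alpha
\]
are self-adjoint. So $P_g^\gamma$ commutes with $Q^\alpha$, and $P^\gamma$ commutes with $Q^\delta$. Also,
\[
u_\alpha^*gu_\beta\in\cV_\delta^*gu_\beta,\qquad u_\alpha^*gu_{\hat\beta}=u_\alpha^*gx_i^{\pm1}u_\beta\in\cV_\alpha^*\C[F]u_\beta\subset\cV_\delta^*\C[F^4]u_\beta .
\]
This proves (1). It also shows that $Q^\delta$ kills the finite part of $T(\alpha,\gamma)$; symmetrically, $P^\gamma$ kills that of $T(\beta,\delta)^*$. Both finite parts are spanned by some of the vectors
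\begin{equation}\label{own}
g,\qquad gx_i,\qquad x_j^*g,\qquad x_j^*gx_i\qquad(g\in G).
\end{equation}
By $G$-independence these are orthonormal, except that $1$ is listed twice when $i=j$. This proves (2).

For (3), note that $u_\alpha u_{\hat\alpha}^*=x_j^{\pm1}\in\C[F]\cY\C[F]$. By \eqref{gauges}, $u_\alpha T(\hat\alpha,\gamma)\subset\C[F^4]\cV_\gamma$. So $T(\hat\alpha,\gamma)$ is orthogonal to the deep part of $T(\alpha,\gamma)$, and vice versa. The finite parts are handled by \eqref{own}. Finally let $i=j$. If $\gamma$ allows $\alpha$, then $1\in T(\alpha,\gamma)$. Otherwise $\gamma=\hat\alpha$ and $u_\alpha\in\C[F]\cV^\circ_\gamma$, so $1\perp T(\alpha,\gamma)$.
\end{proof}

We now decompose $\cT_i=\cH_{(i,+)}\oplus\cH_{(i,-)}\oplus\cH_i$, by recursion on the number of crossings. For a half-edge $h$ at $i$, with $\alpha=\bar h$ at $j$, put
\begin{equation}\label{recursion}
D_\alpha=\cR_j\cap\Big(u_\alpha^*\C[G\setminus S]\cV\oplus\bigoplus_\gamma T(\alpha,\gamma)\cH_\gamma\Big),\qquad\cH_h=e_{ij}D_\alpha .
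\end{equation}
Here $\gamma$ runs over all nine labels, and $\cH_i$ is what remains of $\cT_i$. Informally, $\cH_h$ consists of the words which cross the side $h$ and then continue for some distance in the corresponding coset of $\tG$. By Lemma \ref{tests}(3),
\begin{equation}\label{Dorth}
D_\alpha\perp D_{\hat\alpha}.
\end{equation}
Put
\[
\cX^\circ=\cV\oplus\bigoplus_\gamma\cV^\circ_\gamma\cH_\gamma,\qquad\cE_h=u_h(\cH_h\oplus\cH_i)\quad(h\text{ at }i),\qquad\cX=\cX^\circ\oplus\bigoplus_h\cE_h .
\]
Then $\tA=\bigoplus_{g\in G}g\cX$, and \eqref{recursion} says that
\begin{equation}\label{D}
u_\alpha D_\alpha=\big(\C[S]\cX^\circ\oplus\cE_\alpha\big)^\perp .
\end{equation}
Finally, define
\begin{gather*}
\cZ_j=x_je_{j,j+1}\big(\cR_{j+1}\ominus(D_{(j+1,+)}\oplus D_{(j+1,-)})\big),\qquad\tV=\cX^\circ\oplus\bigoplus_j\cZ_j,\\
\Lambda=\C[G\setminus S]\cX+\sum_h\C[G]u_h\cH_h,\qquad B_1=S\cup\bigcup_hSt_hS\subset\tG .
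\end{gather*}

\begin{lem}\label{wander}
The spaces $k\tV$, $k\in\tG$, are pairwise orthogonal, and $k\tV\subset\Lambda$ for $k\notin B_1$. In particular, as $1\in\tV$, the elements of $\tG$ are orthonormal in $\tA$.
\end{lem}

\begin{proof}
For $h=(i,+)$, put $\cK_h=\cE_h$ and $\cK_{\bar h}=t_{\bar h}\cE_h^\perp$. Let $j=i+1$ and $l=i+2$. Since $\cE_h^\perp=\cR_i\oplus e_{il}D_{(l,+)}$, we have
\[
\cK_{\bar h}=x_j\big(e_{ji}\cR_i\oplus e_{jl}D_{(l,+)}\big),\qquad\cE_{\bar h}=x_j\big(e_{ji}\cR_i\oplus e_{jl}(\cR_l\ominus D_{(l,-)})\big).
\]
By \eqref{Dorth}, $\cE_{\bar h}=\cK_{\bar h}\oplus\cZ_j$. Thus $\cX=\tV\oplus\bigoplus_h\cK_h$, and $t_h\cK_{\bar h}^\perp=\cK_h$ for all six half-edges. By induction on its length, a reduced word $k=gt_hk'$ in $\tG$ satisfies $k\tV\subset g\cK_h$. Together with $\tA=\bigoplus_gg\cX$, this gives the orthogonality.

Let $k\notin B_1$. If $k\in G$, or if $k=gt_hk'$ with $g\notin S$, then $k\tV\subset\C[G\setminus S]\cX$. Otherwise $k'\notin S$. Then $k'\tV$ lies in $g'\cX$ for some $g'\notin S$, or in $g'\cE_{h'}$ for some $(g',h')\ne(1,\bar h)$. By \eqref{D}, $k'\tV\subset u_{\bar h}D_{\bar h}$, and so $k\tV\subset gu_h\cH_h$.
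\end{proof}

Our candidate for the space $\cY$ of the new frame is
\[
\tY=\{\xi\in\tA:\ \xi\Lambda\subset\tV\text{ and }\xi^*\Lambda\subset\tV\}.
\]
By \eqref{gauges},
\begin{equation}\label{first}
\cY\C[F^3]\Lambda\subset\cX^\circ .
\end{equation}
In particular $\cY\subset\tY$. We next describe the elements of $\tY$ that have crossings.

Let $\xi$ be a reduced word \eqref{word} with $n\ge1$. Let $\beta_r$ at $i_r$ and $\alpha_r$ at $j_r$ be the two halves of the side of its $r$th crossing. A \emph{labelling} of $\xi$ is a choice of $\gamma_r\in\{\beta_r,i_r\}$, $1\le r\le n$, such that:
\begin{itemize}
\item $u_{\alpha_n}w_n$ lies in $\C[G\setminus S]\cY\C[G]$ if $\gamma_n=\beta_n$, and in $\C[S]\cY\C[G]$ if $\gamma_n=i_n$;
\item for $1\le r<n$, the letter $w_r$ lies in $T(\alpha_r,\gamma_{r+1})$ if $\gamma_r=\beta_r$, and is orthogonal to it if $\gamma_r=i_r$.
\end{itemize}
A labelled word has a \emph{good start} if one of the following holds:
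\begin{itemize}
\item[(I)] $w_0\in\cV^\circ_{\gamma_1}$;
\item[(II)] $w_0=x_{i_1}$, $j_1=i_1+1$, and for both half-edges $\alpha$ at $j_1$ we have $w_1\perp T(\alpha,\gamma_2)$ if $n\ge2$, or $u_\alpha w_1\in\C[S]\cY\C[G]$ if $n=1$.
\end{itemize}
We call $\xi$ \emph{admissible} if $\xi$ and $\xi^*$ both have labellings with a good start. The labels of $\xi^*$ will be written $\delta_r\in\{\alpha_r,j_r\}$. The elements of $\cY$ are also called admissible.

\begin{lem}\label{admissible}
Admissible words lie in $\tY$.
\end{lem}

\begin{proof}
Let $h$ be a half-edge at $i$, with $\alpha=\bar h$ at $j$. We claim that
\begin{equation}\label{second}
e_{ij}u_\alpha^*\C[G\setminus S]\cX^\circ\subset\cH_h,\qquad e_{ij}u_\alpha^*\C[S]\cX^\circ\subset\cH_i .
\end{equation}
The first inclusion follows from \eqref{D}. For the second, \eqref{D} gives $u_\alpha^*\C[S]\cX^\circ=(\cR_j\ominus D_\alpha)\oplus\cH_{\hat\alpha}$. Multiplication by $e_{ij}$ sends the first summand into $\cH_i$ by definition. It sends the second into $\cH_i$ by \eqref{Dorth}, applied at the third corner.

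Let $\xi$ be admissible with $n\ge1$, and let $\lambda\in\Lambda$. As $\xi^*$ has a good start, $w_n\in\cV_{\delta_n}^*$. So by \eqref{gauges},
\begin{equation}\label{last}
u_\alpha w_n\in\cW\C[F^3]\quad\text{for both half-edges $\alpha$ at }j_n .
\end{equation}
Now \eqref{first} and \eqref{second} give $e_{i_nj_n}w_n\lambda\in\cH_{\gamma_n}$. By \eqref{recursion} and downward induction,
\[
e_{i_rj_r}w_r\cdots e_{i_nj_n}w_n\lambda\in\cH_{\gamma_r}\qquad(1\le r\le n).
\]
In case (I) we conclude that $\xi\lambda\in\cX^\circ$. In case (II) with $n\ge2$, \eqref{recursion} gives $\xi\lambda\in\cZ_{i_1}$. In case (II) with $n=1$, we have $w_1\lambda\in u_\alpha^*\C[S]\cX^\circ$ for both $\alpha$ at $j_1$. So $w_1\lambda$ is orthogonal to $\cT_{j_1}$ and to both $D_\alpha$, and again $\xi\lambda\in\cZ_{i_1}$. The same argument applies to $\xi^*$.
\end{proof}

\begin{lem}\label{span}
The admissible words and $1$ generate $\tA$ as a $\C[\tG]$-bimodule.
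\end{lem}

\begin{proof}
We induct on the number $n$ of crossings, the case $n=0$ being clear. Fix an index sequence with $n\ge1$. If $w_0\in\C[G]u_{\beta_1}$ or $w_n\in u_{\alpha_n}^*\C[G]$, then the word is a combination of translates of words with fewer crossings. So we may assume that $w_0$ and $w_n$ are orthogonal to these respective spaces.

Decomposing $w_n,w_{n-1},\dots,w_1$ in turn, we may assume that $\xi$ has a labelling $(\gamma_r)$. Then decompose $w_0,w_1,\dots,w_{n-1}$ in turn to obtain a labelling $(\delta_r)$ of $\xi^*$. At an inner letter $w_r$ the two tests are $T(\alpha_r,\gamma_{r+1})$ and $T(\beta_{r+1},\delta_r)^*$. By Lemma \ref{tests}(2) and (3), the first labelling survives and the words remain reduced.

By Lemma \ref{tests}(1) with $u_\alpha=1$, we can decompose $w_0$ along the spaces $g\cV_{\gamma_1}^\circ$ and the vectors $gu_h$, with $h$ allowed by $\gamma_1$, without changing any label. Translating by $g^{-1}$ does not change the labels either. So we may assume that (I) holds, or else
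\[
w_0=u_{\hat\beta_1},\qquad\gamma_1=i_1,\qquad\delta_1=j_1 .
\]
In the latter case we call the left end \emph{special}. Treat the right end in the same way.

Suppose the left end is special, and let $l$ be the corner other than $i_1$ and $j_1$. Left multiplication by $t_{\hat\beta_1}^{-1}$ turns $\xi$ into
\[
\xi'=u_{\hat\beta}\,e_{lj_1}w_1\cdots e_{i_nj_n}w_n,
\]
where $\beta$ is the half-edge at $l$ with $\bar\beta=\hat\alpha_1$. If $n=1$ and the right end is also special, then $\xi'\in\cA t_\beta$ and we are done.

Otherwise, decompose $w_1$ using the projection onto $T(\hat\alpha_1,\gamma_2)$ if $n\ge2$, or onto $u_{\hat\alpha_1}^*\C[G\setminus S]\cV$ if $n=1$. Since $\delta_1=j_1$ allows $\hat\alpha_1$, Lemma \ref{tests} shows that this preserves all the conditions obtained so far. Make the corresponding decomposition of $w_{n-1}$ if the right end is special. When $n=2$ and both ends are special, these two decompositions of $w_1$ are compatible by Lemma \ref{tests}(2), because $\gamma_2$ and $\delta_1$ are both corners.

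Now $\xi'$ and $\xi'^*$ have the same labels as $\xi$ and $\xi^*$, apart from $\gamma_1$. If $w_1$ is in the range of the new projection, then $\xi'$ has first label $\beta$. Its first letter $u_{\hat\beta}$ lies in $\C[F]\cY\C[F]u_\beta$, so $\xi'$ is a sum of left $G$-translates of words satisfying (I), with the same labels. If $w_1$ is in the kernel, then one of $\xi,\xi'$ satisfies (II), namely the one whose first crossing starts at $j_1-1$.

A special right end is repaired symmetrically. If both ends were special, then $n\ge2$, and this changes none of $w_0,\dots,w_{n-1}$ and none of the $\gamma_r$. So it preserves the good start of $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{triangle}]
We check the hypotheses of Lemma \ref{criterion} for $\tY$ and $B_1$.

(A). Let $\xi,\xi'\in\tY$ and $k,k'\in\tG$. Choose $m\in\tG$ with $m,k'm\notin B_1$, so that $m,k'm\in\Lambda$. Then $\xi k'm$ and $\xi'm$ lie in $\tV$. By Lemma \ref{wander}, $\ip{k\xi k'}{\xi'}=\ip{k\xi k'm}{\xi'm}$ vanishes unless $k=1$. Taking adjoints, it also vanishes unless $k'=1$. Moreover $\ip{\xi'}{k'}=\ip{\xi'm}{k'm}=0$. With Lemmas \ref{admissible} and \ref{span} this proves (A), and shows that $\tY$ is the span of the admissible words.

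(B). For $\xi,\eta\in\tY$ and $k\notin B_1$ we have $\xi k\eta\Lambda\subset\xi k\tV\subset\xi\Lambda\subset\tV$. The same holds for the adjoint.

(C). Fix $m\in G\setminus S$. For $k\notin B_1$ and $\eta\in\tY$ we have $k\eta m\in\Lambda$. So it suffices to show that $(\xi,\lambda)\mapsto\ip{\xi\lambda}{z}$ has finite rank on $\tY\times\Lambda$ for each reduced word $z$.

Separate the last letter of $\xi$ and the first letter of $\lambda$, writing $\xi=\xi_1w$ and $\lambda=w'\lambda_1$. By \eqref{last}, $u_\alpha w\in\C[G]\cY\C[F^3]$, where $\alpha=\alpha_n$; if $\xi$ has no crossings, read $u_\alpha=1$. By \eqref{gauges}, we may take either $w'\in\C[G\setminus F^4]\cV$, or $w'\in\C[G]u_h$ and $\lambda_1\in\cH_h$. For fixed $p\in\cA$, the form $(w,w')\mapsto\ip{ww'}{p}$ has finite rank. Indeed, in the first case $u_\alpha ww'$ is a concatenation of normal words, and $u_\alpha p$ has only finitely many places where it can be split. In the second case only finitely many elements of $G$ contribute.

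The product $\xi_1(ww')\lambda_1$ is reduced, apart from the term $\tau(ww')\xi_1\lambda_1$ when the two adjacent crossings meet at the same corner. By \eqref{first} we have $u_\alpha w\lambda\perp\cE_\alpha$, so this term occurs only for $\lambda_1\in\cH_{\hat\alpha}$. In that case the crossings merge as $e_{ij}e_{jl}=e_{il}$ with $l\ne i$, and the result is reduced. So $\ip{\xi\lambda}z$ is a finite sum, over the possible positions of the junction in $z$, of products of a linear form in $\xi_1$, a finite rank form in $(w,w')$, and a linear form in $\lambda_1$.

(D). The algebra $\tA$ is generated by $\tG$ and $Y$. It is enough to show that $y\in Y$ is orthogonal to $\xi k\eta$ for $\xi,\eta\in\tY$ and $k\notin B_1$; this also gives $Y\subset\widetilde Y$. Put $\lambda=k\eta m$. By the preceding paragraph, the part of $\xi\lambda$ without crossings is $\xi_0\lambda_0$, where $\xi_0\in\cY$ and $\lambda_0\in\C[G\setminus S]\cV$ are the corresponding parts of $\xi$ and $\lambda$. Hence
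\[
\ip{\xi k\eta}{y}=\ip{\xi_0\lambda_0}{ym}=\ip{\xi_0}{y}\ip{\lambda}{m}=\ip{\xi_0}y\,\tau(k\eta)=0.\qedhere
\]
\end{proof}

\subsection{Construction of the factor}

From now on $G$ is the group \eqref{G}.

\begin{prop}\label{relation}
Let $\cA$ have a $G$-frame $(Y,B)$, let $x_0,x_1,x_2\in\cA$ be $G$-independent, and let $E\subset\cA$ be finite-dimensional. Then there are a tracial $*$-algebra $\cA'$ with a $G$-frame $(Y',B')$ and a surjective $*$-homomorphism $\pi:\cA\to\cA'$ which is the identity on $G$, maps $Y$ into $Y'$, preserves the trace on $E$, and satisfies
\[
\pi(s_0x_1s_1x_2s_2x_0)=1
\]
for some $s_0,s_1,s_2\in\{b^ma^mb^m:m\ge1\}$.
\end{prop}

\begin{proof}
Apply Theorem \ref{triangle}. Then apply Theorem \ref{filling} to $\tA$, with $F$ so large that $E\subset\tA(F)$ and with a retraction $\tG\to G$ from Lemma \ref{retract}. Restrict the resulting map to $\cA$.
\end{proof}

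We use two kinds of triples $x_i$. The first makes a given unitary into a group element. The second writes it as a bounded product of unitaries which almost commute with $a$ or $b$.

\begin{lem}\label{corners1}
Let $(Y,B)$ be a $G$-frame of $\cA$, let $y\in Y$ be a unitary, and let $W\in U(\cA)$. There are $p_1,\dots,p_4$ in the group $\langle G,y\rangle$ such that $x_1=p_1$, $x_2=p_2$, $x_0=p_3W^*p_4$ are $G$-independent.
\end{lem}

\begin{proof}
Take $F$ with $W^*\in\cA(F)$. Choose $g,g'\notin F^2$ with $gFg'\cap B=\varnothing$. Then $ygW^*g'y\in\cY$. Choose $g_1,\dots,g_6\notin B$ with all the $g_i^{\pm1}$ distinct, and put
\[
p_1=yg_1yg_2y,\qquad p_2=yg_3yg_4y,\qquad p_3=yg_5yg,\qquad p_4=g'yg_6y .
\]
The six unitaries $x_i^{\pm1}$ lie in $\cY$ and have distinct first inner angles. So they are orthonormal, and (A) applies.
\end{proof}

\begin{lem}\label{corners2}
Let $\cA$ have a $G$-frame, let $W\in U(\cA)$ and let $\ee>0$. In the free product of $\cA$ with eight copies of $\C[\Z/2]$ there are unitaries $X_1,\dots,X_8$ such that:
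\begin{enumerate}
\item $\|[X_l,a]\|\le\ee$ in every $*$-representation;
\item with $p_l=X_{2l-1}bX_{2l}$, the unitaries $x_1=p_1$, $x_2=p_2$, $x_0=p_3W^*p_4$ are $G$-independent.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z$ generate $\Z/2$, and put $z_j=a^jza^{-j}\in G*\Z/2$. These are free symmetries of trace zero. By the free central limit theorem \cite{VDN}, $H_m=m^{-1/2}\sum_{j=1}^mz_j$ converges in distribution to the semicircle law. The Fourier transform $J_1(2t)/t$ of this law is negative at some $t_*>0$. Fix $m$ so large that $\tau(e^{it_*H_m})<0$ and $2t_*/\sqrt m<\ee$. The unitaries
\[
X^{(n)}(t)=\Big(\prod_{j=1}^m\exp\frac{itz_j}{n\sqrt m}\Big)^n\in\C[G*\Z/2]
\]
converge to $e^{itH_m}$ in the full group C$^*$-algebra, uniformly for $0\le t\le t_*$. Their traces are real, since only words of even length contribute. Also $\|[H_m,a]\|\le2/\sqrt m$. So for large $n$, the intermediate value theorem gives a unitary $X=X^{(n)}(t)$ with $\tau(X)=0$ and $\|[X,a]\|\le\ee$. Let $X_l$ be the copy of $X$ built from the $l$th copy of $\Z/2$.

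Let $\mathbb E$ be the conditional expectation onto $\cA$. Then $\mathbb E(X_l)=0$, and
\[
\mathbb E(X_l^*gX_l)=\tau(X^*gXg^{-1})\,g\qquad(g\in G).
\]
This vanishes unless $g\in\langle a\rangle$, since otherwise $X$ and $gXg^{-1}$ involve disjoint sets of the free symmetries $kzk^{-1}$, $k\in G$. The $X_l$ are free with amalgamation over $\cA$, and $b^{-1}\langle a\rangle b\cap\langle a\rangle$ is trivial. Hence $\mathbb E(x_i^*gx_i)=0$ for $g\ne1$, so for each $i$ and each sign the vectors $gx_i^{\pm1}g'$ are orthonormal. The six unitaries $x_i^{\pm1}$ have different, nonempty sequences of indices $l$. So these six families are orthogonal to each other and to $G$.
\end{proof}

For either kind of triple, the relation in Proposition \ref{relation} reads
\begin{equation}\label{W}
W=p_4\,s_0\,p_1\,s_1\,p_2\,s_2\,p_3 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma$ be given by Lemma \ref{group}. Let $\cP\subset\M_3(N)$ be a weakly dense $*$-subalgebra which contains $\M_3(\C)$ and is spanned by countably many unitaries. By Lemmas \ref{base} and \ref{free}, $\cA_1=\C[\Gamma]*\cP$ has a $G$-frame whose space $Y_1$ contains $\cP^\circ$ and an element $y\in\Gamma$.

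\smallskip\noindent\emph{The limit trace.}
We construct tracial $*$-algebras $\cA_n$ with $G$-frames $(Y_n,B_n)$, and $*$-homomorphisms $\cA_n\to\cA_{n+1}$ which fix $G$ and map $Y_n$ into $Y_{n+1}$. We denote an element and its images by the same symbol.

At stage $n$ we are given a unitary $W_n\in\cA_n$ and a finite-dimensional subspace $E_n=E_n^*\subset\cA_n$. Adjoin eight free symmetries as in Lemma \ref{free}, and call one of them $\zeta_n$. Apply Proposition \ref{relation} with the triple from Lemma \ref{corners2}, for $W_n$ and $\ee=1/n$. Apply it again with the triple from Lemma \ref{corners1}, for $W_n$ and $y$. Both times preserve the trace on $E_n+E_n\zeta_nE_n\zeta_n$. The result is $\cA_{n+1}$, and we choose $E_{n+1}$ to contain the image of this space.

Each $\cA_k$ is a countable union of finite-dimensional subspaces. Fix a countable subset of $U(\cA_k)$ which contains a dense set of the unitaries in each of them. By a diagonal enumeration, we arrange that each of these unitaries equals $W_n$ for infinitely many $n$, and that each element of each $\cA_k$ eventually lies in $E_n$.

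The trace of each element is then eventually constant, so we obtain a tracial state $\tau$ on the direct limit. Let $M$ be the von Neumann algebra of its GNS representation. It is separable, and $a,c,d,b$ are Haar unitaries in it. Since $\cP^\circ$ is mapped into every $Y_n$, the trace on $\cP$ never changes. So $N\subset M$ and $\M_3(\C)\subset M$. Let $K\subset U(M)$ be the $\|\cdot\|_2$-closure of the set of the $W_n$. It is a group containing the image of every $U(\cA_n)$. By \eqref{W} and Lemma \ref{corners1}, each $W_n$ lies in the image of $\Gamma$. Thus $K$ is the closure of the image of $\Gamma$, and $\Gamma$ generates $M$.

For $w\in E_n$, freeness gives $\tau(w^*\zeta_nw\zeta_n)=|\tau(w)|^2$. Hence
\begin{equation}\label{asymp}
\lim_n\|[x,\zeta_n]\|_2^2=2\|x-\tau(x)1\|_2^2\qquad(x\in M).
\end{equation}
So $M$ is a \twoone factor. It has property (T) in the sense of \cite{CJ}, because $\Gamma$ has property (T) and a $\Gamma$-central vector in an $M$-bimodule is $M$-central.

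\smallskip\noindent\emph{Density.}
We show that $K=U(M)$. Let $\mathfrak L$ be the complex span of the self-adjoint $h\in M$ with $e^{ith}\in K$ for all real $t$. By the Lie product formulas, $\mathfrak L$ is a $*$-closed Lie algebra, and all its self-adjoint elements have this property. It is closed under bounded $\|\cdot\|_2$-limits and under conjugation by $K$. Call a projection \emph{algebraic} if it comes from a projection in some $\cA_n$. Algebraic projections lie in $\mathfrak L$. They generate $M$, since $\Gamma$ is generated by torsion elements.

Write $M=\M_3(\C)\otimes M_0$, with matrix units $f_{ij}\in\mathfrak L$. The space $A_0=\{x\in M_0:f_{ij}x\in\mathfrak L\}$ is the same for all $i\ne j$. Since $[f_{12}x,f_{23}x']=f_{13}xx'$, it is a von Neumann subalgebra. Put $A=\M_3(\C)\otimes A_0$.

Let $h=\sum f_{ij}h_{ij}\in\mathfrak L$. Taking commutators with the $f_{ii}$ shows that $h_{ij}\in A_0$ for $i\ne j$. Applying this to $[h,f_{ij}x]$ with $x\in A_0$ gives $h_{ii}x-xh_{jj}\in A_0$. It follows that
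\[
h-E_A(h)\in A'\cap M\qquad(h\in\mathfrak L).
\]
In particular the center of $A$ commutes with all algebraic projections, so $A$ is a factor.

Write an algebraic projection as $p=q+r$, with $q=E_A(p)$ and $r\in A'\cap M$. For $x\in A$, the identity $p^2=p$ gives $[x,q^2-q]+2[x,q]r=0$. Applying $E_A$ shows that both terms vanish. Since $\|[x,q]r\|_2=\|[x,q]\|_2\|r\|_2$, either $r=0$ or $q$ is a scalar. So every algebraic projection lies in $A$ or in $A'$.

If $A\ne M$, then some non-scalar algebraic projection $p$ lies in $A'$. By \eqref{asymp}, for large $n$ the algebraic projection $(1+\zeta_n)/2$ commutes neither with $p$ nor with $f_{11}$. So it lies neither in $A$ nor in $A'$, a contradiction. Hence $A_0=M_0$.

Now $\mathfrak L$ contains $f_{11}xx'-f_{jj}x'x$ for all $x,x'\in M_0$ and $j\neq1$, and therefore contains $f_{11}[x,x']$. By Dixmier averaging it contains $f_{11}M_0$. So $\mathfrak L=M$ and $K=U(M)$.

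\smallskip\noindent\emph{The diameter.}
By \eqref{W} and Lemma \ref{corners2}, each $W_n$ is a product $v_0b_1v_1\cdots b_{10}v_{10}$, where the $b_i$ are powers of $b$ and the $v_i$ are unitaries with $\|[v_i,a]\|\le1/n$. Every tail of the sequence $(W_n)$ is dense in $U(M)$. So every unitary $V\in M^\cU$ has the form
\[
V=v_0b_1v_1\cdots b_{10}v_{10},\qquad v_i\in U(\{a\}'\cap M^\cU),\quad b_i\in U(\{b\}'\cap M^\cU).
\]
Conjugation by a unitary is an isometry of the commutation graph of $M^\cU$. Each $v_i$ fixes the vertex $a$. Each $b_i$ fixes $b$, which is joined to $a$ by the path $a,c,d,b$, so $b_i$ moves $a$ by at most $6$. Therefore $VaV^*$ is at distance at most $60$ from $a$. All Haar unitaries of $M^\cU$ are unitarily conjugate, so any pair of them is conjugate to a pair $(a,VaV^*)$. This completes the proof.
\end{proof}

\begin{remark}
In Lemma \ref{corners1}, the elements $g,g',g_1,\dots,g_6$ can be taken to be powers of $a$. So \eqref{W} also shows that $U(M)$ is the closure of a finite product of cyclic groups, each generated by one of $a$, $b$ and $y$.
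\end{remark}

\end{document}
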